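# Arbitrarily weak pinning localizes the membrane model in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the membrane model with δ-pinning of any strength ε > 0 has bounded variance and exponentially decaying covariance in dimensions 2 and 3. This answers a question of Bolthausen, Cipriani and Kurt, and of Schweiger. As ε → 0, the correlation length is of order $\varepsilon^{-1}$ for $d=2$ and $\varepsilon^{-2/5}$ for $d=3$. The proof of decay covers every $d\ge2$ and all uniformly convex interactions. It adapts the idea of David, Gloria and Mayboroda of using a first-passage distance as an Agmon weight.

## 1. Introduction

Let $d\ge2$. Let $V$ be smooth and even, with $V(0)=0$ and $\lambda^{-1}\le V''\le\lambda$. Put $\Delta u(x)=\sum_{y\sim x}(u(y)-u(x))$. For finite $\Lambda\subset\mathbb Z^d$, the pinned membrane model is

$$
P^\varepsilon_\Lambda(d\phi)=\frac1{Z^\varepsilon_\Lambda}\,e^{-\sum_{x\in\mathbb Z^d}V(\Delta\phi(x))}\prod_{x\in\Lambda}\big(d\phi_x+\varepsilon\delta_0(d\phi_x)\big)\prod_{x\notin\Lambda}\delta_0(d\phi_x).
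$$

The field is centred. The *Gaussian case* is $V(t)=t^2/2$. The *pinned set* is $A=\{x:\phi_x=0\}\supset\Lambda^c$.

### Previous results

For gradient interfaces, any pinning produces exponential decay of covariances [DV, IV, BV]. The proofs use a random walk representation, which the membrane lacks. For the membrane in $d=1$, weak pinning does not localize [CD]. For the Gaussian membrane in $d\ge2$, the following was known.

* Sakagawa [Sa1, Sa2] proved that the pinning free energy is positive for every $\varepsilon>0$.
* Bolthausen, Cipriani and Kurt proved stretched-exponential decay of covariances for $d\ge4$ [BCK1], and exponential decay for $d\ge5$ [BCK2].
* Schweiger [Sc] proved exponential decay for $d\ge4$, at the rate $c/\xi$ tabulated below, with a prefactor of order $\xi^2\sigma$. In these dimensions he also found the order of the variance and of the density of pins, and constructed the infinite-volume field.

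The dimensions $d=2,3$, which include the physical one, remained open. The authors of [BCK2] write: "It is well possible that exponential decay of correlations is true also for lower dimensions d = 2,3, but we do not know of a method which could successfully be applied." Schweiger [Sc, §1.1] lists both the variance and the decay as open there. He notes that the pinned set is too correlated to be compared with a Bernoulli set.

### New results

For $\varepsilon\le1/e$ define $\xi$ and $\sigma$ by the table. For larger $\varepsilon$ use their values at $1/e$.

| | $d=2$ | $d=3$ | $d=4$ | $d\ge5$ |
|---|---|---|---|---|
| $\xi$ | $\varepsilon^{-1}$ | $\varepsilon^{-2/5}$ | $\varepsilon^{-1/4}(\log\frac1\varepsilon)^{3/8}$ | $\varepsilon^{-1/4}$ |
| $\sigma^2$ | $\varepsilon^{-2}$ | $\varepsilon^{-2/5}$ | $\log\frac1\varepsilon$ | $1$ |

All constants $c,C,\varepsilon_0$, including those implicit in $\asymp$, depend only on $d$ and $\lambda$. Distances are taken in the sup norm $|\cdot|$. Define the root-mean-square covariance

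$$
\Gamma(x,y)=\Big(E^\varepsilon_\Lambda\big[E^\varepsilon_\Lambda(\phi_x\phi_y\mid A)^2\big]\Big)^{1/2}.
$$

**Theorem 1 (localization).** *For all $d\ge2$, $\varepsilon>0$, finite $\Lambda$ and $x,y\in\mathbb Z^d$,*

$$
|E^\varepsilon_\Lambda(\phi_x\phi_y)|\le\Gamma(x,y)\le C\sigma^2e^{-c|x-y|/\xi}.
$$

*In the Gaussian case, $P^\varepsilon_\Lambda$ converges weakly as $\Lambda\uparrow\mathbb Z^d$ to a translation-invariant measure $P^\varepsilon$, whose covariance obeys the same bound.*

With $\Lambda_N=[-N,N]^d\cap\mathbb Z^d$, define the free energy and the structure factor by

$$
F_N=\frac1{|\Lambda_N|}\log\frac{Z^\varepsilon_{\Lambda_N}}{Z^0_{\Lambda_N}},\qquad S_N(k)=\frac1{|\Lambda_N|}E^\varepsilon_{\Lambda_N}\Big|\sum_xe^{ik\cdot x}\phi_x\Big|^2 .
$$

**Theorem 2 (critical behaviour).** *Let $d\ge2$ and $\varepsilon\le\varepsilon_0$.*

*(a) If $\operatorname{dist}(x,\Lambda^c)\ge\xi$, then $E^\varepsilon_\Lambda\phi_x^2\asymp\sigma^2$ and $P^\varepsilon_\Lambda(\phi_x=0)\asymp\varepsilon/\sigma$.*

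*(b) Both $\liminf_N F_N$ and $\limsup_N F_N$ are $\asymp\varepsilon/\sigma$.*

*(c) For $k\in[-\pi,\pi]^d$, both $\liminf_N S_N(k)$ and $\limsup_N S_N(k)$ are $\asymp(|k|^4+\xi^{-4})^{-1}$.*

*(d) In the Gaussian case with $d=4$, $E^\varepsilon\phi_0^2=\frac{|\log\varepsilon|}{32\pi^2}+O(|\log\varepsilon|^{1/2})$.*

**Theorem 3 (the rate is sharp).** *In the Gaussian case let $d\in\{2,3\}$ and $\varepsilon\le\varepsilon_0$. If $\Lambda$ contains all sites within distance $C\xi$ of the segment $[x,y]$, then*

$$
\Gamma(x,y)\ge c\sigma^2e^{-C|x-y|/\xi}\qquad\text{and}\qquad\operatorname{Cov}(\phi_x^2,\phi_y^2)\ge2\,\Gamma(x,y)^2 .
$$

Theorem 1 settles the open problem. To our knowledge it is also the first such result for non-Gaussian membranes in any $d\ge2$. For Gaussian membranes in $d\ge4$ it improves the prefactor in [Sc]. Theorem 2(d) closes the factor-two gap in [Sc, Theorem 1.5(a)].

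Theorems 2(c) and 3 give the two senses in which $\xi$ is the correlation length. We do not prove a pointwise lower bound on the signed covariance, which is expected to oscillate.

### Method

David, Gloria and Mayboroda [DGM] prove exponential decay of the Green function of a Schrödinger operator whose nonnegative random potential may vanish on large regions. They use Agmon's method [Ag] with a first-passage distance as the weight, so that the weight varies only where the operator is coercive. We use this idea in Section 5. Rank-one perturbation, their other tool, gives Theorem 3.

Two of their ingredients are unavailable here: Harnack's inequality and independence. We replace the first by declaring a block good when its pins enforce a Poincaré inequality. We replace the second by showing that a good block makes its neighbours good with high conditional probability. The idea of growing the pinned set outward from existing pins comes from [DV, IV, BV]. Poincaré-type inequalities due to pins also appear in [BCK2, Sc].

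## 2. Preliminaries

We write $\|\cdot\|$ for the $\ell^2$ norm, $\phi(f)=\langle f,\phi\rangle$, and $\nabla_iu(x)=u(x+e_i)-u(x)$. For finitely supported $u$, summation by parts gives $\|\nabla^2u\|=\|\Delta u\|$.

For $t\ge1$ let

$$
s(t)^2=\sum_{r\in\{1,2,4,\dots\},\ r\le t}r^{4-d}.
$$

This is of order $t^{4-d}$, $\log 2t$ or $1$ according as $d<4$, $d=4$ or $d>4$. With $\bar\varepsilon=\min(\varepsilon,1/e)$ and $1\le t\le t'$,

$$
t^{4-d}\le Cs(t)^2,\qquad s(t)\le s(t')\le C\frac{t'}ts(t),\qquad s(\xi)\asymp\sigma,\qquad\bar\varepsilon\xi^4=\sigma^3. \tag{1}
$$

Let $\psi_n$ be the law of the difference of two independent uniform points of $[0,n)^d\cap\mathbb Z^d$. It is supported in $\{|x|\le n-1\}$, and

$$
\|\nabla_i\psi_n\|_1\le2/n,\qquad\|\Delta\psi_n\|_1\le4d/n^2. \tag{2}
$$

### Conditioning on the pinned set

Let $\zeta=\zeta_\Lambda$ be the law of $A$, and let $X_A$ be the finite-dimensional space of functions vanishing on $A$. Given $A$, the field has law $\nu_A=Z_A^{-1}e^{-\sum V(\Delta\phi)}d\phi$ on $X_A$. Moreover $\zeta(A)\propto\varepsilon^{|A\cap\Lambda|}Z_A$.

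Let $G_A(x,y)$ be the inverse of the matrix $\Delta^2$ restricted to $A^c$, extended by zero. Then

$$
G_A[f]:=\langle f,G_Af\rangle=\sup\{\langle f,u\rangle^2:u\in X_A,\ \|\Delta u\|\le1\}, \tag{3}
$$

which is decreasing in $A$.

We use the Helffer–Sjöstrand formula [HS, NS]; see [Th] for its use with the unpinned membrane. On $H^1(\nu_A;X_A)$ consider the coercive form

$$
\mathcal Q(U,W)=\nu_A\Big(\sum_{x\notin A}\langle\partial_{\phi_x}U,\partial_{\phi_x}W\rangle+\sum_xV''(\Delta\phi(x))\,\Delta U(x)\,\Delta W(x)\Big).
$$

Let $U_g$ be the solution of $\mathcal Q(U_g,W)=\nu_A\langle g,W\rangle$ for all $W$. The formula states that

$$
\nu_A\big(\phi(f)\phi(g)\big)=\nu_A\langle f,U_g\rangle. \tag{4}
$$

In the Gaussian case $U_g$ is simply $G_Ag$.

Apply Cauchy–Schwarz to $\mathcal Q(U_f,u)=\langle f,u\rangle$ for constant $u\in X_A$, and apply (3) to $\mathcal Q(U_f,U_f)=\nu_A\langle f,U_f\rangle$. This gives

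$$
\lambda^{-1}G_A[f]\le\nu_A(\phi(f)^2)\le\lambda G_A[f]. \tag{5}
$$

For $x\notin A$, the density $\Phi$ of $\phi_x$ under $\nu_A$ is even, and it is log-concave by Prékopa's theorem. Such a density satisfies $\frac1{12}\le\Phi(0)^2\int t^2\Phi(t)\,dt\le\frac12$ [He]. Hence

$$
\frac{\zeta(A\cup\{x\})}{\zeta(A)}=\varepsilon\Phi(0)\asymp\frac{\varepsilon}{\sqrt{G_A(x,x)}}. \tag{6}
$$

In the Gaussian case this ratio equals $\varepsilon(2\pi G_A(x,x))^{-1/2}$, which increases with $A$. The theorems of Fortuin–Kasteleyn–Ginibre and Holley [Ho] then give the following property, observed in [Sc].

**(FKG)** *In the Gaussian case $\zeta_\Lambda$ is positively associated. For any set $F$, the measure $\zeta_{\Lambda\setminus F}=\zeta_\Lambda(\cdot\mid A\supset F)$ stochastically dominates $\zeta_\Lambda$ conditioned on any value of $A\cap F$.*

### A Sobolev inequality

Let $Q$ be a lattice cube of side $n\ge2$. The seminorm $\|\nabla^ju\|_Q$ includes only differences all of whose points lie in $Q$. Let $\Pi_Q$ be the orthogonal projection of $\ell^2(Q)$ onto affine functions. Every affine $p$ satisfies

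$$
|\nabla p|\le Cn^{-1-d/2}\|p\|_Q,\qquad|p(x)|\le C\Big(1+\frac{\operatorname{dist}(x,Q)}n\Big)n^{-d/2}\|p\|_Q. \tag{7}
$$

**Lemma 4.** *For $u:Q\to\mathbb R$ and $v=u-\Pi_Qu$,*

$$
n^{-2}\|v\|_Q+n^{-1}\|\nabla v\|_Q+s(n)^{-1}\max_Q|v|\le C\|\nabla^2u\|_Q .
$$

*Proof.* Choose an affine $p$ such that $u-p$ and each $\nabla_i(u-p)$ have mean zero on the boxes where they are defined. Two applications of the Poincaré inequality bound the first two terms with $u-p$ in place of $v$. Since $v=(u-p)-\Pi_Q(u-p)$, (7) gives the same bounds for $v$. This also bounds the third term if $n<8$.

Let $n\ge8$ and $x\in Q$. After reflections, $x+[0,n/2)^d\subset Q$. Let $M$ be maximal with $2^{M+2}\le n/2$. Consider the lattice cubes

$$
J_{-1}=x+[0,4)^d,\qquad J_m=x+[2^m,2^{m+2})^d\quad(0\le m\le M),\qquad J_{M+1}=Q .
$$

No point lies in more than four of them. Each $J_m\cap J_{m+1}$ is a cube of side at least 2 and comparable to $2^m$, within distance $C2^m$ of $x$. Put $p_m=\Pi_{J_m}u$. The $\ell^2$ bound and (7) give

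$$
|p_m(x)-p_{m+1}(x)|\le C2^{m(2-d/2)}\big(\|\nabla^2u\|_{J_m}+\|\nabla^2u\|_{J_{m+1}}\big).
$$

Also $|u(x)-p_{-1}(x)|\le C\|\nabla^2u\|_{J_{-1}}$. Sum over $m$ and apply Cauchy–Schwarz. ∎

## 3. Good blocks

Let $L=\lceil K\xi\rceil$, where $K\ge2$ is fixed at the end of Section 4. Until then, constants do not depend on $K$. For $z\in\mathbb Z^d$ define the block $Q_z=(Lz+[0,L)^d)\cap\mathbb Z^d$, and put $Q_z^r=\bigcup_{|z'-z|\le r}Q_{z'}$.

Call a block $Q$ **good** for $A$ if

$$
\|\Pi_Qu\|_Q\le L^2\|\nabla^2u\|_Q\quad\text{for every $u$ vanishing on }A\cap Q,
$$

and **bad** otherwise. Goodness depends only on $A\cap Q$ and is preserved by adding pins. Blocks disjoint from $\Lambda$ are good, so only finitely many blocks are bad.

**Lemma 5.** *Let $r\ge1$ and $\kappa=3+d/2$. If $Q=Q_z^r$ contains a good block, then every $u\in X_A$ satisfies*

$$
L^{-2}\|u\|_Q+L^{-1}\|\nabla u\|_Q+s(L)^{-1}\max_Q|u|\le Cr^\kappa\|\nabla^2u\|_Q .
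$$

*Proof.* Put $D=\|\nabla^2u\|_Q$ and $p=\Pi_Qu$. Lemma 4 and (1) give the bound for $u-p$. On the good block $Q'$, goodness and Lemma 4 give $\|u\|_{Q'}\le CL^2D$. Thus

$$
\|p\|_{Q'}\le\|u\|_{Q'}+\|u-p\|_Q\le Cr^2L^2D .
$$

By (7), $|\nabla p|\le Cr^2L^{1-d/2}D$, and $|p|\le Cr^3L^{2-d/2}D$ on $Q$. With (1), this gives the bound for $p$. ∎

**Lemma 6.** *Let $B$ contain each site of a block $Q$ independently with probability $q$. Then $Q$ is bad for $B$ with probability at most $Cs(L)^2/(qL^4)$.*

*Proof.* Give $\mathbb R^Q$ the Hilbert norm

$$
\big(\|\Pi_Qu\|_Q^2+L^4\|\nabla^2u\|_Q^2\big)^{1/2},
$$

and let $\|\cdot\|_*$ be the dual norm. By Lemma 4, (7) and (1), each evaluation $u\mapsto u(x)$ has dual norm at most $Cs(L)L^{-2}$.

Let $p_0,\dots,p_d$ be an $\ell^2(Q)$-orthonormal basis of the affine functions. Define the random functionals

$$
T_i(u)=\sum_{x\in Q}\big(1-q^{-1}\mathbf 1_B(x)\big)p_i(x)u(x).
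$$

The coefficients in brackets are independent and centred, with variance at most $1/q$. The dual norm is Hilbertian, so

$$
\mathbb E\sum_i\|T_i\|_*^2\le Cs(L)^2/(qL^4).
$$

If $u$ vanishes on $B$, then $T_i(u)=\langle p_i,u\rangle$, and therefore

$$
\|\Pi_Qu\|_Q^2\le\Big(\sum_i\|T_i\|_*^2\Big)\big(\|\Pi_Qu\|_Q^2+L^4\|\nabla^2u\|_Q^2\big).
$$

So $Q$ is good whenever $\sum_i\|T_i\|_*^2\le\frac12$. Markov's inequality completes the proof. ∎

## 4. Bad blocks are rare

Let $\mathcal B=\{z:Q_z\text{ is bad}\}$ and $\theta=(2e\,3^d)^{-2}$.

**Proposition 7.** *If $K=K(d,\lambda)$ is large enough, then $\zeta(S\subset\mathcal B)\le\theta^{|S|}$ for all finite $S$, all $\Lambda$ and all $\varepsilon>0$.*

*Proof.* *Step 1: one block.* Condition on a value of $A\setminus Q_z$ for which some neighbouring block of $Q_z$ is good. By Lemma 5 and (3), $G_A(x,x)\le Cs(L)^2$ for all $x\in Q_z$, whatever $A\cap Q_z$ is. By (6), each site of $Q_z$ is pinned with probability at least

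$$
q=c\bar\varepsilon/s(L),
$$

conditionally on all other sites. This is trivially true for sites outside $\Lambda$. Revealing the sites one at a time, we see that $A\cap Q_z$ dominates a Bernoulli($q$) set. By Lemma 6 and (1), the conditional probability that $Q_z$ is bad is at most

$$
\frac{Cs(L)^3}{\bar\varepsilon L^4}\le\frac{CK^3\sigma^3}{\bar\varepsilon K^4\xi^4}=\frac CK. \tag{8}
$$

For large $K$ it follows that, whenever $z\in T$ has a nearest neighbour outside the finite set $T$,

$$
\zeta(\mathcal B=T)\le\frac{C_1}K\,\zeta(\mathcal B=T\setminus\{z\}). \tag{9}
$$

*Step 2: removing clusters.* Let $\emptyset\ne S\subset T$ with $T$ finite, and let $U$ be the union of the connected components of $T$ that meet $S$. Every nonempty $U'\subset U$ has a point with a neighbour outside $U'$. That neighbour is not in $T\setminus U$, because $U$ is a union of components. We can therefore remove the points of $U$ one at a time using (9):

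$$
\zeta(\mathcal B=T)\le(C_1/K)^{|U|}\zeta(\mathcal B=T\setminus U).
$$

For fixed $U$ the map $T\mapsto T\setminus U$ is injective. So $U$ is the union of the components of $\mathcal B$ meeting $S$ with probability at most $(C_1/K)^{|U|}$.

There are at most $2^{(2d+1)n}$ sets $U\supset S$ of size $n$ all of whose components meet $S$. Indeed, in site percolation with parameter $\frac12$, the events "$U$ is open and its outer boundary is closed" are disjoint for these sets. Each has probability at least $2^{-(2d+1)n}$. Hence, for large $K$,

$$
\zeta(S\subset\mathcal B)\le\sum_{n\ge|S|}\big(2^{2d+1}C_1/K\big)^n\le\theta^{|S|}.\qquad∎
$$

In $d=1$ one has $s(L)^3\asymp L^{9/2}$ and (8) fails, consistent with the transition found in [CD].

We now fix $K$, so that $L\asymp\xi$ and $s(L)\asymp\sigma$. Let $r_z$ be the least integer $r\ge1$ such that $Q_z^r$ contains a good block. Proposition 7 gives

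$$
\zeta(r_z>r)\le\theta^{(2r+1)^d}\qquad(r\ge1), \tag{10}
$$

so each moment of $r_z$ is bounded uniformly in $z$, $\Lambda$ and $\varepsilon$. By Lemma 5, for $f$ supported in $Q_z$,

$$
G_A[f]^{1/2}\le Cr_z^\kappa\,[f],\qquad\text{where }[f]:=\min\big(\sigma\|f\|_1,\ \xi^2\|f\|\big). \tag{11}
$$

## 5. The Agmon estimate and proof of Theorem 1

Fix $z_0$. A path is a sequence of block indices with consecutive terms at sup-distance 1. Define the first-passage time

$$
\tau(z)=\min\{\text{number of good blocks on a path from }z_0\text{ to }z\},
$$

counting both endpoints.

Let $n=|z-z_0|$ and suppose $\tau(z)\le n/2$. An optimal path can be taken self-avoiding, and then at least $n/2$ of its first $n+1$ blocks are bad. A union bound and Proposition 7 give

$$
\zeta(\tau(z)\le n/2)\le3^{dn}\,2^{n+1}\,\theta^{n/2}=2e^{-n}. \tag{12}
$$

Let $\bar\tau$ equal $\tau(z)$ on $Q_z$, and put $h=\psi_L*\bar\tau$. For $|z-z'|=1$ we have $\tau(z')\le\tau(z)+\mathbf 1\{Q_{z'}\text{ good}\}$. Thus $|\bar\tau-\tau(z)|\le1$ on $Q_z^1$, and $\bar\tau$ is constant there if $Q_z^1$ contains no good block. By (2), for $x\in Q_z$ and $y\sim x$,

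$$
|h(x)-\tau(z)|\le1,\qquad L|h(y)-h(x)|+L^2|\Delta h(x)|\le C\,\mathbf 1\{r_z=1\}. \tag{13}
$$

**Proposition 8.** *There is $\mu=\mu(d,\lambda)>0$ such that, with $w=e^{\mu h}$, for all $A,f,g$,*

$$
|\nu_A(\phi(f)\phi(g))|\le2\lambda\,G_A[w^{-1}f]^{1/2}\,G_A[wg]^{1/2}.
$$

*Proof.* For $|t|\le1$ and $v\in X_A$ put $R_tv=e^{-th}\Delta(e^{th}v)-\Delta v$. With $a_{xy}=e^{t(h(y)-h(x))}-1$,

$$
R_tv(x)=\sum_{y\sim x}a_{xy}\,(v(y)-v(x))+v(x)\sum_{y\sim x}a_{xy}.
$$

By (13), $|a_{xy}|\le C|t|/L$, and

$$
\sum_{y\sim x}a_{xy}=t\Delta h(x)+O(t^2L^{-2})=O(|t|L^{-2}).
$$

For $x\in Q_z$ all the $a_{xy}$ vanish unless $r_z=1$, in which case Lemma 5 applies to $Q_z^1$. These cubes have bounded overlap, so

$$
\|R_tv\|^2\le Ct^2\sum_{z:\,r_z=1}\Big(L^{-2}\|\nabla v\|^2_{Q_z^1}+L^{-4}\|v\|_{Q_z^1}^2\Big)\le Ct^2\|\Delta v\|^2. \tag{14}
$$

For $u\in X_A$ and $v=wu$ we have, pointwise,

$$
\Delta u\cdot\Delta(w^2u)=(\Delta v+R_{-\mu}v)(\Delta v+R_\mu v).
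$$

By (14), for small $\mu$ and every $\phi$,

$$
\sum_xV''(\Delta\phi(x))\,\Delta u(x)\,\Delta(w^2u)(x)\ge(\lambda^{-1}-C\mu)\|\Delta v\|^2\ge\frac1{2\lambda}\|\Delta v\|^2 .
$$

Test the equation for $U=U_g$ with $W=w^2U$. The weight depends on $A$ but not on $\phi$, so the first term of $\mathcal Q(U,w^2U)$ is nonnegative. With $D^2=\nu_A\|\Delta(wU)\|^2$, we obtain from (3)

$$
\frac{D^2}{2\lambda}\le\nu_A\langle wg,wU\rangle\le G_A[wg]^{1/2}D .
$$

By (4), the covariance equals $\nu_A\langle w^{-1}f,wU\rangle$. Its absolute value is at most $G_A[w^{-1}f]^{1/2}D$. ∎

*Proof of Theorem 1.* Let $f$ be supported in $Q_z$ and $g$ in $Q_{z_0}$. Since $\tau(z_0)\le1$, Proposition 8, (11) and (13) give

$$
|\nu_A(\phi(f)\phi(g))|\le C(r_zr_{z_0})^\kappa e^{-\mu\tau(z)}[f][g].
$$

By (12), $\zeta(e^{-4\mu\tau(z)})\le Ce^{-c|z-z_0|}$. Cauchy–Schwarz and (10) now yield

$$
\zeta\Big(\nu_A(\phi(f)\phi(g))^2\Big)^{1/2}\le Ce^{-c|z-z_0|}[f][g]. \tag{15}
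$$

Taking $f=\mathbf 1_{\{x\}}$ and $g=\mathbf 1_{\{y\}}$ proves the bound on $\Gamma$. The first inequality of the theorem is Jensen's.

In the Gaussian case $E_\Lambda^\varepsilon e^{i\phi(f)}=\zeta_\Lambda(e^{-G_A[f]/2})$ for finitely supported $f$. By (FKG) this is nonincreasing in $\Lambda$. It therefore converges to its infimum over all finite $\Lambda$, which is invariant under translations of $f$. Finally, $E^\varepsilon_\Lambda\phi_x^4=3\Gamma(x,x)^2\le C\sigma^4$ gives tightness and convergence of the covariances. ∎

## 6. Proof of Theorem 2

Put $D_x=\operatorname{dist}(x,A)$ and $\ell=(\sigma/\varepsilon)^{1/d}$. The table shows that

$$
\ell\le\xi,\qquad s(\ell)\asymp\sigma,\qquad\ell^{-d}\sigma^{-2}=\xi^{-4},
$$

with $\ell=\xi$ when $d\le3$. Also $\ell\to\infty$ as $\varepsilon\to0$.

**Lemma 9.** *Let $F\subset\mathbb Z^d$ and $R\ge1$. Suppose that $\#\{x:0<\operatorname{dist}(x,F)\le3r\}\le mr^d$ for $1\le r\le R$. Then there is $\eta:\mathbb Z^d\to[0,1]$ with $\eta=1$ on $F$, with $\eta=0$ at distance at least $3R$ from $F$, and with $\|\Delta\eta\|^2\le Cm/s(R)^2$.*

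*Proof.* For dyadic $r\le R$ let $\eta_r=\psi_r*\mathbf 1\{\operatorname{dist}(\cdot,F)\le2r\}$. It equals 1 at distance at most $r+1$ from $F$, and 0 at distance at least $3r$. Thus $\Delta\eta_r$ is supported in $\{r<\operatorname{dist}(\cdot,F)\le3r\}$, and it is bounded by $C/r^2$. Each point lies in at most two of these supports. So $\eta=s(R)^{-2}\sum_rr^{4-d}\eta_r$ satisfies

$$
\|\Delta\eta\|^2\le Cs(R)^{-4}\sum_rr^{8-2d}\,r^{-4}\,mr^d=Cm/s(R)^2 .\qquad∎
$$

Take $F=\{x\}$ and $R=D_x/3$, and use $\eta$ in (3). If $D_x<3$, use $\mathbf 1_{\{x\}}$ instead. We obtain

$$
G_A(x,x)\ge c\,s(D_x)^2\qquad(x\notin A). \tag{16}
$$

**Lemma 10.** *There is a constant $a\in(0,\frac12]$ such that, for every $\Lambda$ and $x\in\Lambda$,*

$$
\rho(x):=\zeta(x\in A)\le t_x^{-d},\qquad\text{where }t_x=\min\big(a\ell,\operatorname{dist}(x,\Lambda^c)\big).
$$

*Proof.* We may assume $a\ell\ge1$. Let $M=\max_{x\in\Lambda}t_x^d\rho(x)$. Fix $x\in\Lambda$ and write $t=t_x$. If $|y-x|\le t/2$, then $y\in\Lambda$ and $t_y\ge t/2$, so $\rho(y)\le2^dMt^{-d}$. By (6) and (16),

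$$
\rho(x)\le C\varepsilon\,\zeta\Big(\frac{\mathbf 1_{x\notin A}}{s(D_x)}\Big)\le C\varepsilon\Big(\frac1{s(t)}+\sum_{0<|y-x|\le t/2}\frac{\rho(y)}{s(|y-x|)}\Big)\le\frac{C\varepsilon(1+M)}{s(t)} .
$$

The last step uses $1/s(r)\le Ct/(r\,s(t))$ and $\sum_{0<|y|\le t}|y|^{-1}\le Ct^{d-1}$. By (1) again,

$$
t^d\rho(x)\le C(1+M)\,\varepsilon t^{d-1}\ell/s(\ell)\le Ca^{d-1}(1+M).
$$

For small $a$ this gives $M\le(1+M)/2$, that is, $M\le1$. ∎

Put $b=a/6$, and take $\varepsilon_0$ small enough that $b\ell\ge3$. If $\operatorname{dist}(x,\Lambda^c)\ge\xi$, Lemma 10 gives

$$
\zeta(D_x\le b\ell)\le(3b\ell)^d(a\ell)^{-d}\le\tfrac14. \tag{17}
$$

**Part (a).** The upper bounds are Theorem 1 and Lemma 10. The lower bound on the variance follows from (5), (16) and (17). By (10), (11) and (17), the event $\{x\notin A,\ G_A(x,x)\le C\sigma^2\}$ has probability at least $\frac12$. Summing (6) against $\zeta$ over this event gives $\rho(x)\ge c\varepsilon/\sigma$.

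**Part (b).** Let $\rho_N(t)$ be the expected fraction of pinned sites in $\Lambda_N$ at pinning strength $t$. Then

$$
F_N=\int_0^\varepsilon\rho_N(t)\,\frac{dt}t .
$$

By (6) and (16), $\rho_N(t)\le Ct$, so Fatou's lemma applies in both directions. By (a), both limits are comparable to $\int_0^\varepsilon dt/\sigma(t)\asymp\varepsilon/\sigma(\varepsilon)$.

**Part (c), upper bound.** Decompose a function $f$ into its restrictions to blocks and sum (15). This gives $E^\varepsilon_\Lambda\phi(f)^2\le C\xi^4\|f\|^2$, and hence $S_N(k)\le C\xi^4$.

Let $\omega(k)=4\sum_i\sin^2(k_i/2)\asymp|k|^2$. For $k\neq0$, let $f(x)$ be $\cos(k\cdot x)$ or $\sin(k\cdot x)$. Then for $u\in X_A$,

$$
|\langle f,u\rangle|=\omega(k)^{-1}|\langle f,\Delta u\rangle|\le\omega(k)^{-1}|\Lambda_{N+1}|^{1/2}\|\Delta u\| .
$$

By (3) and (5), $S_N(k)\le C|k|^{-4}$.

**Part (c), lower bound.** Apply Lemma 9 with $F=A$, $R=b\ell/3$ and $m=C|A\cap\Lambda_N|+CN^{d-1}$. Put $\chi=1-\eta\in X_A$. For large $N$, (17) and Lemma 10 give

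$$
\zeta\Big(\sum_x\chi(x)\Big)\ge\tfrac12|\Lambda_N|,\qquad\zeta\big(\|\Delta\chi\|^2\big)\le C\ell^{-d}\sigma^{-2}|\Lambda_N|=C\xi^{-4}|\Lambda_N| .
$$

Let $u(x)=e^{ik\cdot x}\chi(x)$. Since $\omega(k+k')\le2\omega(k)+2\omega(k')$, Plancherel's identity gives

$$
\|\Delta u\|^2\le8\|\Delta\chi\|^2+8\omega(k)^2|\Lambda_N| .
$$

Apply (3) and (5) to the real and imaginary parts of $u$, and then use Cauchy–Schwarz. This gives

$$
\zeta\Big(\sum_x\chi(x)\Big)^2\le\lambda|\Lambda_N|S_N(k)\;\zeta\big(\|\Delta u\|^2\big).
$$

Hence $S_N(k)\ge c(|k|^4+\xi^{-4})^{-1}$.

**Part (d).** The lower bound

$$
E^\varepsilon\phi_0^2\ge\frac{|\log\varepsilon|}{32\pi^2}-C\log|\log\varepsilon|
$$

is [Sc, Theorem 1.5(a)]. For the upper bound let $u\in X_A$. Since $0\le1-\hat\psi_L(k)\le\min(1,CL^2|k|^2)$,

$$
|(u-\psi_L*u)(0)|^2\le\|\Delta u\|^2\int_{[-\pi,\pi]^4}\frac{(1-\hat\psi_L)^2}{\omega^2}\frac{dk}{(2\pi)^4}\le\Big(\frac{\log L}{8\pi^2}+C\Big)\|\Delta u\|^2 .
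$$

Also $\|\psi_L\|\le L^{-2}$, so Lemma 5 gives $|\psi_L*u(0)|\le Cr_0^\kappa\|\Delta u\|$. By (3) and (10),

$$
\zeta(G_A(0,0))\le\frac{\log L}{8\pi^2}+C\sqrt{\log L}.
$$

Since $\log L=\frac14|\log\varepsilon|+O(\log|\log\varepsilon|)$, this proves (d). ∎

## 7. Proof of Theorem 3

Conditioning on $A$ gives

$$
\operatorname{Cov}(\phi_x^2,\phi_y^2)=2\zeta\big(G_A(x,y)^2\big)+\operatorname{Cov}_\zeta\big(G_A(x,x),G_A(y,y)\big).
$$

The last term is nonnegative by (FKG). It remains to bound $\Gamma(x,y)^2=\zeta(G_A(x,y)^2)$ from below.

By symmetry take $x=0$ and $y_1=|y|$. In this section $z$ denotes a site. Let $I$ be the real segment $[0,y]$, and assume that $\Lambda$ contains all sites within $10L$ of $I$.

**Step 1: an empty tube beside a row of good blocks.** Let $T$ be the set of sites within $3L$ of $I$. Let $F$ be the union of the blocks within distance 1 of $I+20Le_2$. Since $|y_2|\le y_1$, the two segments are at least $10L$ apart. Hence $\operatorname{dist}(T,F)\ge6L$.

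Let $\mathcal G$ be the event that all blocks of $F$ are good, and let $\mathcal E=\mathcal G\cap\{A\cap T=\emptyset\}$. The set $F$ has at most $C(1+|y|/L)$ blocks, and $|T|\le C\ell^d(1+|y|/L)$. By (FKG), Proposition 7, and Lemma 10 applied in $\Lambda\setminus F$,

$$
\zeta(\mathcal E)\ge\zeta(\mathcal G)\,\zeta_{\Lambda\setminus F}(A\cap T=\emptyset)\ge(1-\theta)^{C(1+|y|/L)}\big(1-(a\ell)^{-d}\big)^{|T|}\ge ce^{-C|y|/L}. \tag{18}
$$

**Step 2: regularity.** Let $A\in\mathcal G$ and $u\in X_A$. By Lemma 5, $|u|\le C\sigma\|\Delta u\|$ within distance $10L$ of $I$. In particular $G_A(z,z)\le C\sigma^2$ for $z\in T$.

For $v\in T$ put $\delta(t)=u(v+t)-u(v)$. Second differences annihilate affine functions. So for $0<|t|\le L$, Lemma 4 and $d\le3$ give

$$
|\delta(2t)-2\delta(t)|\le Cs(|t|)\|\Delta u\|\le C\sigma(|t|/L)^{1/2}\|\Delta u\| .
$$

Let $m$ be maximal with $2^m|t|\le L$. The identity

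$$
\delta(t)=2^{-m}\delta(2^mt)-\sum_{j<m}2^{-j-1}\big(\delta(2^{j+1}t)-2\delta(2^jt)\big)
$$

then shows that $|\delta(t)|\le C\sigma(|t|/L)^{1/2}\|\Delta u\|$.

For $z\in T\setminus A$ let $u_z=G_A(z,\cdot)/G_A(z,z)$. Then $u_z(z)=1$, $\Delta^2u_z=0$ off $A\cup\{z\}$, and $\|\Delta u_z\|^2=1/G_A(z,z)$. If $D_z\ge\alpha L$ with $\alpha\le1$, then (16) gives $G_A(z,z)\ge c\alpha^2\sigma^2$. Therefore

$$
|u_z(v)|\le\frac C\alpha,\qquad|u_z(v+t)-u_z(v)|\le\frac C\alpha\Big(\frac{|t|}L\Big)^{1/2}\qquad(v\in T,\ |t|\le L). \tag{19}
$$

In particular there is a constant $\gamma\in(0,\frac12]$ such that

$$
u_z(v)\ge\tfrac12\quad\text{whenever }D_z\ge\alpha L\text{ and }|v-z|\le\gamma\alpha^2L. \tag{20}
$$

Taking $z=0$ and $\alpha=1$ gives

$$
G_A(0,v)\ge c\sigma^2\qquad(A\in\mathcal E,\ |v|\le\gamma L). \tag{21}
$$

With (18), this proves the theorem when $|y|\le\gamma L$.

**Step 3: a chain of boxes.** Suppose $|y|>\gamma L$. Put

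$$
n=\lceil|y|/L\rceil,\qquad l=|y|/n\in[\gamma L,L],\qquad\alpha=\gamma/4,\qquad\beta=\gamma\alpha^2 .
$$

For $0\le j\le n$ let $B_j$ be the set of sites within $\beta L$ of $jy/n$, and let $B_{n+1}=\{y\}$. For $0\le j\le n+1$ let

$$
\mathcal E_j=\mathcal G\cap\big\{A\text{ contains no }v\in T\text{ with }v_1>(j-\tfrac12)l\big\}.
$$

Let $j\le n$, $A\in\mathcal E_j$ and $z\in B_j$. Since $\beta L\le l/4$, we have $D_z\ge l/4\ge\alpha L$, and both $A$ and $A\cup\{z\}$ belong to $\mathcal E_{j+1}$. We claim that, for small $\varepsilon$,

$$
\frac1{|B_{j+1}|}\sum_{v\in B_{j+1}}u_z(v)^2\ge c. \tag{22}
$$

For $j=n$ this follows from (20). If it fails for $j<n$, there is a sequence of examples with $\varepsilon\to0$ along which the left side tends to zero. Translate by $-jy/n$ and rescale space by $L$. Along a subsequence, $y/(nL)$ converges to a vector $\bar y$ with $\bar y_1=|\bar y|\in[\gamma,1]$, and the rescaled $z$ converges to a point $\bar z$ with $|\bar z|\le\beta$.

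By (19) and Arzelà–Ascoli, a further subsequence of the rescaled $u_z$ converges locally uniformly on

$$
\Omega=\{v\in\mathbb R^d:|v|<3,\ v_1>-\bar y_1/2\}
$$

to a continuous function $\bar u$ with $\bar u(\bar z)=1$. Each compact subset of $\Omega$ is eventually free of pins. Summation by parts against smooth test functions therefore shows that $\bar u$ is weakly biharmonic on $\Omega\setminus\{\bar z\}$. Hence it is real analytic on this connected set.

But $\bar u$ vanishes on the open cube of radius $\beta$ about $\bar y$. So it vanishes on all of $\Omega\setminus\{\bar z\}$, contradicting continuity at $\bar z$. This proves (22).

**Step 4: rank-one perturbation.** Gaussian conditioning on $\phi_z=0$ gives

$$
G_A(0,z)\,u_z(v)=G_A(0,v)-G_{A\cup\{z\}}(0,v).
$$

Let $g_j(A)$ be the average of $G_A(0,\cdot)^2$ over $B_j$. Square the identity, average over $v\in B_{j+1}$, and use (22):

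$$
c\,G_A(0,z)^2\le g_{j+1}(A)+g_{j+1}(A\cup\{z\})\qquad(A\in\mathcal E_j,\ z\in B_j).
$$

Multiply by $\zeta(A)/|B_j|$ and sum over $A\in\mathcal E_j$ and $z\in B_j$. By (6) and Step 2,

$$
\frac{\zeta(A\cup\{z\})}{\zeta(A)}\ge\frac{c\varepsilon}\sigma=c\,\xi^{-d}\ge\frac c{|B_j|}.
$$

The map $(A,z)\mapsto A\cup\{z\}$ is injective because $A\cap B_j=\emptyset$. Therefore

$$
\zeta(\mathbf 1_{\mathcal E_j}g_j)\le C\,\zeta(\mathbf 1_{\mathcal E_{j+1}}g_{j+1})\qquad(0\le j\le n).
$$

Iterate this, and use $\mathcal E\subset\mathcal E_0$ together with (21) and (18):

$$
\zeta\big(G_A(0,y)^2\big)\ge C^{-n-1}\,c\sigma^4\,\zeta(\mathcal E)\ge c\sigma^4e^{-C|y|/\xi}.\qquad∎
$$
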